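\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathcal A}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\G}{\Gamma}
\newcommand{\bj}{{\mathbf j}}
\DeclareMathOperator{\bap}{bap}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[On the metric approximation property]
{On the metric approximation property for $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L05 and 46B28; Secondary 43A30, 46L07, 20E08}

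\begin{abstract}
We show that the bounded approximation property does not imply the metric
approximation property for $C^*$-algebras, nor for preduals of von Neumann
algebras. For each positive integer $q$ we give an explicit finitely
presented group which is weakly amenable with constant at most $1+1/q$, and
whose reduced $C^*$-algebra and Fourier algebra both fail the metric
approximation property. Its group factor is isomorphic to $\B(\ell_2)$ as a
Banach space, but is not seemingly injective in the sense of Pisier.

We deduce that every real number $\lambda\ge 1$ is the Banach space
approximation constant of a simple exact $C^*$-algebra, and of the predual of a
${\rm II}_1$ factor.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine which numbers occur as the approximation constant
of a $C^*$-algebra, regarded only as a Banach space. In particular, we answer
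in the negative the question whether a $C^*$-algebra with the bounded
approximation property must have the metric approximation property.

We begin with the Banach space background. For a Banach space $X$, let
$\bap(X)\in[1,\infty]$ be the infimum of all $\lambda$ for which $id_X$ is a
point-norm limit of finite-rank operators of norm at most $\lambda$. The space
has the \emph{bounded approximation property} (BAP) if $\bap(X)<\infty$, and the
\emph{metric approximation property} (MAP) if $\bap(X)=1$. Grothendieck proved
that the two properties agree for reflexive spaces and for separable dual
spaces. Figiel and Johnson \cite{FJ} showed by a renorming argument that they
differ in general. Renorming is of no use for $C^*$-algebras, where the
norm is determined by the algebraic structure.

Nuclear $C^*$-algebras have the MAP (see \cite{BO}). Haagerup \cite{Ha}
discovered that the reduced $C^*$-algebras of free groups also have it, and his
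theorem was extended in \cite{DH}, \cite{JV} and \cite{BN}. At the other
extreme, Szankowski \cite{Sz} proved that $\B(\ell_2)$ fails the approximation
property, and the recent preprint \cite{SL3} obtains the same conclusion for
$C^*_r(SL_3(\Z))$. In all these cases the constant is $1$ or $\infty$. We know
of no earlier example of a $C^*$-algebra, or of a von Neumann algebra predual,
whose constant lies strictly between the two.

Intermediate constants are familiar in the completely bounded theory. Let $\G$ be a
countable group, with reduced $C^*$-algebra $C^*_r(\G)$, von Neumann algebra
$VN(\G)$ and Fourier algebra $A(\G)=VN(\G)_*$. The \emph{Cowling--Haagerup
constant} $\Lambda(\G)$ is the infimum of all $c$ for which the function $1$ is a
pointwise limit of finitely supported functions whose Fourier multipliers have
cb-norm at most $c$. The group is \emph{weakly amenable} if
$\Lambda(\G)<\infty$. Evidently
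\begin{equation}\label{F1.1}
\bap(C^*_r(\G))\le\Lambda(\G)\quad\text{and}\quad \bap(A(\G))\le\Lambda(\G).
\end{equation}
Cowling and Haagerup \cite{CH} showed that $\Lambda(\G)=2n-1$ for lattices in
$Sp(n,1)$. This gives no lower bound for the left-hand sides in (\ref{F1.1}),
because a contraction may have arbitrarily large cb-norm.

Our examples are HNN extensions of $\Z^4$. Let $e_1,\dots,e_4$ be the standard
basis of $\Z^4$. For an integer $q\ge1$, let $\G_q$ be obtained from $\Z^4$ by
adjoining five generators $t_1,\dots,t_5$, subject to the relations which say that
conjugation by $t_1,\dots,t_4$ acts as follows:
\begin{equation}\label{F1.rel}
\begin{array}{lll}
t_1: & e_2\mapsto e_2+e_3, & e_3\mapsto e_3,\\
t_2: & e_1\mapsto e_1+e_4, & e_4\mapsto e_4,\\
t_3: & e_1\mapsto e_2, & e_2\mapsto e_1,\\
t_4: & e_1\mapsto e_1+e_3, & qe_2\mapsto qe_2+e_1+e_4 .
\end{array}
\end{equation}
The generator $t_5$ satisfies no relation. It makes $\G_q$ a free product with
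$\Z$, so that $C^*_r(\G_q)$ is simple \cite{PS} and $VN(\G_q)$ is a
${\rm II}_1$ factor.

\begin{theorem}\label{T1}
For every $q\ge1$ the group $\G_q$ is weakly amenable, and
\[
1<\bap(C^*_r(\G_q))\le\Lambda(\G_q)\le 1+\frac1q,\qquad
1<\bap(A(\G_q))\le 1+\frac1q .
\]
Thus $C^*_r(\G_q)$ and $A(\G_q)$ have the BAP, and even the completely bounded
approximation property, but neither has the MAP.
\end{theorem}

Pisier \cite{Pi2} calls a von Neumann algebra \emph{seemingly injective} if its
identity factors through some $\B(H)$ as a normal unital positive map followed by
a complete contraction. He showed that the free group factors have this property,
and deduced that they are isomorphic to $\B(\ell_2)$ as Banach spaces. The
converse deduction is impossible.

\begin{corollary}\label{C1}
The ${\rm II}_1$ factor $VN(\G_q)$ is isomorphic to $\B(\ell_2)$ as a Banach
space, but it is not seemingly injective.
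\end{corollary}

Since the constants in Theorem \ref{T1} tend to $1$, suitable tensor products
reach every value.

\begin{theorem}\label{T2}
For every real number $\lambda\ge1$ there are a unital separable simple exact
$C^*$-algebra $\A$ and a ${\rm II}_1$ factor $\M$ with separable predual such
that
\[
\bap(\A)=\bap(\M_*)=\lambda .
\]
\end{theorem}

In \S2 we attach a constant $\kappa$ to any multiple HNN extension $\G$ of a
finitely generated free abelian group. It is the least total variation of
absolutely continuous complex measures of mass one which are almost invariant
under the partial isomorphisms defining $\G$. For $\G_q$ we show that positive
measures cannot be almost invariant, while measures with a small negative part can.
The first assertion is a variant of the classical projective line argument for
relative property (T) (see \cite{Bu}).

In \S3 we prove that the MAP forces $\kappa=1$. Almost invariant measures were
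extracted from completely bounded approximations by Ozawa and Popa \cite{OP} and
by Ozawa \cite{Oz}. We have only contractions at our disposal, and we use
multiplicative domains instead. This technique is due to Choi \cite{Ch}, and was
applied to almost completely isometric maps by Junge, Ozawa and Ruan
\cite[\S3]{JOR}. We need its Jordan version (see \cite{St}).

In \S4 we prove that $\Lambda(\G)\le\kappa$. The closest earlier result is that
of Cornulier and Valette \cite{CV}, who treat the case where all edge groups have
finite index. In that case a weakly amenable group always has $\Lambda=1$, so it is
essential for us to allow infinite index. Our proof builds on the familiar
factorization of the kernel $r^{d(x,y)}$ on a tree along rays to a fixed end
(compare \cite{PSz} and \cite{BP}). Theorem \ref{T2} is proved in \S5, and
\S6 contains some remarks and questions.

\section{HNN extensions of free abelian groups}

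Let $W$ be a finite-dimensional real vector space or a discrete abelian group. We
write $B(W)$ for the Banach algebra of Fourier transforms of complex measures on
the dual group, with the total variation norm. The ideal $A(W)$ consists of
the transforms of absolutely continuous measures. Composition with a continuous
homomorphism is a contraction between the spaces $B(W)$, and composition with an
isomorphism is an isometry. For $W'\subseteq W$ we denote by $\|f\|_{B(W')}$ the
norm of the restriction of $f$.

\begin{lemma}\label{L2.1}
Let $W$ be a finite-dimensional real vector space, $f\in A(W)$ and $g\in B(W)$.
Then $f(x)g(sx)\to g(0)f(x)$ in the norm of $B(W)$ as $s\to0$.
\end{lemma}

\begin{proof}
If $f=\hat F$ and $g=\hat\mu$, the norm of the difference is at most
$\int\|F(\cdot-s\zeta)-F\|_1\,d|\mu|(\zeta)$. This tends to zero by dominated
convergence.
\end{proof}

The following notation is kept until the end of \S4. Let $N$ be a lattice in a
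finite-dimensional Euclidean space $V$, and let $m\ge1$. For $1\le j\le m$, let
$\theta_j:L_j\to L_{-j}$ be an isomorphism between two subgroups of $N$, and put
\[
\G=\langle\, N,t_1,\dots,t_m \mid t_j\,l\,t_j^{-1}=\theta_j(l)
\ \ (l\in L_j,\ 1\le j\le m)\,\rangle .
\]
We set $t_{-j}=t_j^{-1}$, $\theta_{-j}=\theta_j^{-1}$ and
$J=\{\pm1,\dots,\pm m\}$. For $j\in J$, let $V_j$ be the real span of $L_j$ and
$P_j$ the orthogonal projection of $V$ onto $V_j$. We extend $\theta_j$ to a linear
isomorphism $V_j\to V_{-j}$. The \emph{defect} of $\psi\in B(V)$ is
\[
\df(\psi)=\max_{j\in J}\|\psi\circ\theta_j-\psi\|_{B(V_j)} .
\]
The indices $j$ and $-j$ contribute the same number. We define
\[
\kappa=\sup_{\e>0}\ \inf\{\|\psi\|:\ \psi\in A(V),\ \psi(0)=1,\
\df(\psi)\le\e\}\in[1,\infty].
\]

The group $\G_q$ is of this form, with $N=\Z^4$ and $m=5$. Here $L_5=0$, and
\[
V_{\pm1}={\rm span}\{e_2,e_3\},\quad V_{\pm2}={\rm span}\{e_1,e_4\},\quad
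V_{\pm3}=V_4={\rm span}\{e_1,e_2\}.
\]
The fourth map is
\begin{equation}\label{F2.theta}
\theta_4(x_1,x_2,0,0)=(x_1+x_2/q,\ x_2,\ x_1,\ x_2/q).
\end{equation}
Its range $V_{-4}$ meets each of $V_1,V_2,V_3$ only in $0$.

\begin{proposition}\label{P2.2}
For the group $\G_q$ we have $1<\kappa\le1+1/q$.
\end{proposition}

\begin{proof}
We first prove the upper bound. Let $G(x_1,x_2)=\exp(-x_1^2-x_2^2)$. For $s>0$,
\begin{equation}\label{F2.gauss}
\|G(x_1+sx_2,x_2)-G(x_1,x_2)\|_{B(\R^2)}\le s .
\end{equation}
Indeed, the two functions are the transforms of Gaussian measures with relative
entropy $s^2/2$, and Pinsker's inequality applies. Consider the positive definite
function
\[
\psi_s(x)=G(x_1,x_2)\,G(sx_3,sx_4),
\]
which has norm one in $A(\R^4)$. It is invariant under $\theta_3$. Using the
coordinates $(x_2,sx_3)$ on $V_1$ and $(x_1,sx_4)$ on $V_2$, we get from
(\ref{F2.gauss}) that
\[
\|\psi_s\circ\theta_j-\psi_s\|_{B(V_j)}\le s\qquad(j=1,2).
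\]
Put $h_s=\psi_s-\psi_s\circ\theta_4\in A(V_4)$. By (\ref{F2.theta}),
\[
h_s(x_1,x_2)=G(x_1,x_2)-G(x_1+x_2/q,x_2)\,G(sx_1,sx_2/q).
\]
Hence $h_s(0)=0$, and $\limsup_{s\to0}\|h_s\|\le1/q$ by Lemma \ref{L2.1} and
(\ref{F2.gauss}).

We now remove the error $h_s$ while hardly changing $\psi_s$ on $V_1,V_2,V_3$.
Write $P=P_{-4}$ and let
\[
k_n(x)=h_s(\theta_4^{-1}Px)\exp(-n^2|x-Px|^2).
\]
This is a tensor product of a function in $A(V_{-4})$ and a function in
$A(V_{-4}^\perp)$. Thus $k_n\in A(\R^4)$, $\|k_n\|=\|h_s\|$ and $k_n(0)=0$. For
$j=1,2,3$ the map $1-P$ is injective on $V_j$, so that $\exp(-|x-Px|^2)$ restricts to
an element of $A(V_j)$. Since $h_s(0)=0$, Lemma \ref{L2.1} gives
\[
\|k_n\|_{B(V_j)}=\big\|h_s(\theta_4^{-1}Px/n)\exp(-|x-Px|^2)\big\|_{B(V_j)}
\longrightarrow0\qquad(n\to\infty).
\]
Let $\psi=\psi_s+k_n$. On $V_4=V_3$ we have
$\psi\circ\theta_4=\psi_s\circ\theta_4+h_s=\psi_s$, and hence
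$\psi\circ\theta_4-\psi=-k_n$. Therefore $\df(\psi)\le2s$ for large $n$, while
$\psi(0)=1$ and $\|\psi\|\le1+\|h_s\|$. Letting $s\to0$ we obtain
$\kappa\le1+1/q$.

Suppose now that $\kappa=1$. Then there are $F_n\in L_1(\R^4)$ with $\int F_n=1$,
$\|F_n\|_1\to1$ and $\df(\hat F_n)\to0$. The first two conditions imply that
$\|F_n-|F_n|\|_1\to0$, so we may assume that $F_n$ is a probability density. Let
$(X_1,\dots,X_4)$ be a random vector with density $F_n$, and write $Y\sim Y'$ if
the total variation distance between the laws of $Y$ and $Y'$ tends to zero as
$n\to\infty$. The condition on the defect says that
\begin{align}
(X_2+X_3,X_3)&\sim(X_2,X_3),& (X_1+X_4,X_4)&\sim(X_1,X_4),\label{F2.a}\\
(X_2,X_1)&\sim(X_1,X_2),&
\Big(X_1+X_3,\,X_2+\frac{X_1+X_4}q\Big)&\sim(X_1,X_2).\label{F2.b}
\end{align}
By (\ref{F2.a}), $X_2/X_3+1\sim X_2/X_3$. It follows that $|X_2/X_3|\to\infty$ in
probability, and in the same way $|X_1/X_4|\to\infty$ in probability. Hence
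\[
\frac{|X_3|+|X_4|}{|X_1|+|X_2|}\longrightarrow0\quad\text{in probability.}
\]
Let $\nu$ be a weak$^*$ cluster point of the laws of $[X_1:X_2]$ on the real
projective line. By (\ref{F2.b}), the probability measure $\nu$ is invariant under
\[
[u:v]\mapsto[v:u]\quad\text{and}\quad[u:v]\mapsto[u:v+u/q].
\]
The second map is a nonzero translation in the chart $u\ne0$, so $\nu$ is the point
mass at $[0:1]$. This point is moved by the first map, a contradiction.
\end{proof}

\section{Contractive approximations and multiplicative domains}

A unital contraction between $C^*$-algebras is positive but need not be
$2$-positive, so its multiplicative domain is in general only a Jordan algebra.
The next lemma shows that commutators are not affected by this difficulty.

\begin{lemma}\label{L3.1}
Let $\pi:\A\to\B(K)$ be a unital representation of a $C^*$-algebra, and let
$T_n:\A\to\B(K)$ be linear contractions such that $T_n(a)\to\pi(a)$ in the weak
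operator topology for every $a\in\A$. Let $u$ be a unitary in the closed linear
span of the commutators of $\A$. Then for every $\zeta\in K$,
\[
\sup_{\|x\|\le1}\big|\big\langle\big(\pi(u)^*T_n(uxu^*)\pi(u)-T_n(x)\big)
\zeta,\zeta\big\rangle\big|\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Fix a free ultrafilter on $\mathbb N$, and define $\Theta:\ell_\infty(\A)\to\B(K)$
by letting $\Theta((x_n))$ be the weak operator limit of $T_n(x_n)$ along it. Then
$\Theta$ is a contraction which agrees with $\pi$ on the constant sequences. In
particular it is unital, and hence positive.

Let $a\in\A$ and $x\in\ell_\infty(\A)$ be self-adjoint, and let $s\in\R$. Kadison's
inequality \cite{Ka} gives $\Theta(sa+x)^2\le\Theta((sa+x)^2)$. The terms in $s^2$
cancel. Dividing by $s$ and letting $s\to\pm\infty$, we obtain
\begin{equation}\label{F3.J}
\Theta(ax+xa)=\pi(a)\Theta(x)+\Theta(x)\pi(a).
\end{equation}
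By linearity this holds for all $a\in\A$ and $x\in\ell_\infty(\A)$. Write
$J_a(x)=ax+xa$, so that $\Theta J_a=J_{\pi(a)}\Theta$. If $c=ab-ba$, then
\[
(J_aJ_b-J_bJ_a)(x)=cx-xc .
\]
Hence $\Theta(cx-xc)=\pi(c)\Theta(x)-\Theta(x)\pi(c)$. Combining this with
(\ref{F3.J}) for $c$, we get
\[
\Theta(cx)=\pi(c)\Theta(x)\quad\text{and}\quad\Theta(xc)=\Theta(x)\pi(c).
\]
These identities pass to the closed span of the commutators, which contains $u$
and $u^*$. Thus $\Theta(uxu^*)=\pi(u)\Theta(x)\pi(u)^*$. Since the ultrafilter and
the bounded sequence $x$ are arbitrary, the lemma follows.
\end{proof}

We denote the canonical unitaries of $C^*_r(\G)$ by $u_g$ and the canonical trace
by $\tau$. For a bounded finite-rank map $S:C^*_r(\G)\to VN(\G)$, let
\[
\p_S(g)=\tau(S(u_g)u_g^*)\qquad(g\in\G).
\]
Writing $S$ as a sum of rank-one maps, we see that $\p_S\in\ell_2(\G)$.

\begin{lemma}\label{L3.2}
Let $T_n:C^*_r(\G)\to VN(\G)$ be finite-rank contractions such that
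$\p_n=\p_{T_n}\to1$ pointwise. Then $\|\p_n\|_{B(N)}\le1$. If $t\in\G$ and $u_t$
lies in the closed span of the commutators of $C^*_r(\G)$, then along a subsequence
\[
\|\p_n(t\,\cdot\,t^{-1})-\p_n\|_{B(N)}\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Let $E:VN(\G)\to VN(N)$ be the trace-preserving conditional expectation. Write
$VN(N)=C(\Omega)$, and let $\mathbb P$ be the Radon probability measure on $\Omega$
given by $\tau$. For $s\in\Omega$ consider the state $\rho_s(y)=E(y)(s)$ on
$VN(\G)$. Then $\tau=\int\rho_s\,d\mathbb P(s)$, the function
$l\mapsto\rho_s(u_l)$ is a character of $N$, and for any $S$ as above
\[
\p_S(l)=\int\rho_s(S(u_l))\,\overline{\rho_s(u_l)}\,d\mathbb P(s)\qquad(l\in N).
\]
Since $B(N)=C^*_r(N)^*$, and multiplication by a character is isometric on this
space, we have
\begin{equation}\label{F3.B}
\|\p_S\|_{B(N)}\le\int\|\rho_s\circ S\|\,d\mathbb P(s).
\end{equation}
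The map $s\mapsto\rho_s\circ S$ is norm continuous, because $S$ has finite rank.
Taking $S=T_n$ proves the first assertion.

Put $y_{n,g}=T_n(u_g)-u_g$. Then $\|y_{n,g}\|_2^2\le2-2\,{\rm Re}\,\p_n(g)\to0$.
After passing to a subsequence, we may assume that
$\sum_n\|y_{n,g}\|_2^2<\infty$ for every $g$. Since
\[
\int\rho_s(u_h^*y_{n,g}^*y_{n,g}u_h)\,d\mathbb P(s)=\|y_{n,g}\|_2^2,
\]
almost every $s$ has the property that $\rho_s(u_h^*y_{n,g}^*y_{n,g}u_h)\to0$ for
all $g,h\in\G$. Fix such an $s$. Let $(\pi_s,\zeta_s)$ be the GNS representation of
$\rho_s$, and let $K$ be the closure of $\pi_s(C^*_r(\G))\zeta_s$. For every
$a\in C^*_r(\G)$, the compression of $\pi_s(T_n(a))$ to $K$ converges strongly to
$\pi_s(a)|_K$. By Lemma \ref{L3.1}, the maps
\[
S_n(x)=u_t^*T_n(u_txu_t^*)u_t-T_n(x)
\]
satisfy $\|\rho_s\circ S_n\|\to0$. Since $\|S_n\|\le2$ and
$\p_{S_n}(g)=\p_n(tgt^{-1})-\p_n(g)$, the second assertion follows from
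(\ref{F3.B}) and dominated convergence.
\end{proof}

\begin{theorem}\label{T3.3}
Suppose that $m\ge2$. If $C^*_r(\G)$ or $A(\G)$ has the MAP, then $\kappa=1$.
\end{theorem}

\begin{proof}
Either hypothesis provides maps $T_n$ as in Lemma \ref{L3.2}. In the second case we
take adjoints and restrict them to $C^*_r(\G)$.

The elements $t_1,\dots,t_m$ are free, as one sees by factoring out $N$. If
$1\le i,j\le m$ and $i\ne j$, the conjugates $g_k=t_i^kt_jt_i^{-k}$ are also free.
Therefore $\|u_{g_1}+\dots+u_{g_n}\|\le2\sqrt n$ by \cite{AO}. Each difference
$u_{t_j}-u_{g_k}$ is a commutator, so $u_{t_j}$ is in the closed span of the
commutators. We apply Lemma \ref{L3.2} to $t_1,\dots,t_m$ in turn and restrict to
$L_j$. Along a subsequence we get
\begin{equation}\label{F3.inv}
\|\p_n\circ\theta_j-\p_n\|_{B(L_j)}\longrightarrow0\qquad(1\le j\le m).
\end{equation}

Write $\p_n|_N=\hat\mu_n$, where $\mu_n$ is a measure on the torus $\hat N$. It is
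absolutely continuous because $\p_n\in\ell_2(\G)$. Moreover $\|\mu_n\|\le1$, and
$\mu_n$ converges weak$^*$ to the point mass at $0$. Consequently the total variation
of $\mu_n$ outside any neighborhood of $0$ tends to zero.

Let $O$ be a small ball about $0$ in $V^*$, which we identify with its image in
$\hat N$. Let $\psi_n\in A(V)$ be the Fourier transform of $\mu_n|_O$, regarded as a
measure on $V^*$. Then $\|\psi_n\|\le1$, $\psi_n(0)\to1$ and
$\|\psi_n-\p_n\|_{B(N)}\to0$. The function $\psi_n\circ\theta_j-\psi_n$ on $V_j$ is
the transform of a measure carried by a small ball in $V_j^*$. If $O$ is small
enough, the covering map $V_j^*\to\hat L_j$ is injective on that ball. Hence
\[
\|\psi_n\circ\theta_j-\psi_n\|_{B(V_j)}=\|\psi_n\circ\theta_j-\psi_n\|_{B(L_j)},
\]
which tends to zero by (\ref{F3.inv}). The functions $\psi_n/\psi_n(0)$ show that
$\kappa=1$.
\end{proof}

\section{Weak amenability}

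The \emph{Schur norm} $\|k\|_S$ of a kernel $k$ on $\G\times\G$ is the infimum of
$\sup_x\|\alpha(x)\|\sup_y\|\beta(y)\|$ over all Hilbert space factorizations
$k(x,y)=\langle\alpha(x),\beta(y)\rangle$. The cb-norm of the multiplier given by a
function $\p$ on $\G$ is the Schur norm of $\p(x^{-1}y)$ (see \cite{BF}). The Schur
norm is submultiplicative for pointwise products. The indicator function of a
rectangle has norm at most one, and so does that of a set $\{(x,y):v(x)=w(y)\}$. For
$X\subseteq\G$ we put $\|k\|_X=\|1_{X\times X}k\|_S$.

\begin{lemma}\label{L4.1}
Let $W$ be a Euclidean space, $f=\hat\mu\in B(W)$, and let $u,u',w,w':\G\to W$ be
arbitrary maps with $|w|,|w'|\le\eta$. Then
$\|f(u(x)+u'(y))\|_S\le\|f\|$, and
\[
\|f(u(x)+u'(y)+w(x)+w'(y))-f(u(x)+u'(y))\|_S
\le2\int\min(2,\eta|\zeta|)\,d|\mu|(\zeta).
\]
The right-hand side tends to zero with $\eta$.
\end{lemma}

\begin{proof}
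Write $f$ as an integral of characters. The first kernel becomes an integral of
rank-one unimodular kernels. For the second, use also the identity
$ab-1=(a-1)b+(b-1)$ with $a=e^{i\zeta\cdot w(x)}$ and $b=e^{i\zeta\cdot w'(y)}$.
\end{proof}

Let $T$ be the Bass--Serre tree of $\G$ (see \cite{Se}). Its vertices are the cosets
$gN$. Its oriented edges with \emph{label} $j\in J$ are the cosets $gL_j$. The edge
$gL_j$ goes from $gN$ to $gt_j^{-1}N$, and its reverse $gt_j^{-1}L_{-j}$ has label
$-j$.

We embed each coset $v=gN$ as a lattice in an affine space $F_v$ over $V$. The points
of $F_v$ are written $g+z$, with $g\in v$ and $z\in V$, subject to the rule
$gn+z=g+(n+z)$ for $n\in N$. The difference of two points of $F_v$ is thus a
well-defined vector in $V$, and it is unchanged by the left action of $\G$.

For an edge $gL_j$ from $v$ to $w$, we call $g+V_j\subseteq F_v$ its \emph{wall},
and define
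\[
p_{wv}:F_v\to F_w,\qquad p_{wv}(g+z)=gt_j^{-1}+\theta_jP_jz .
\]
The defining relations of $\G$ show that this does not depend on the choice of $g$ in
$gL_j$. The map $p_{wv}$ is affine, with linear part $\theta_jP_j$. Its range is the
wall of the reverse edge, and $p_{vw}p_{wv}$ is the orthogonal projection of $F_v$
onto $g+V_j$. For $x\in\G$ and any vertex $v$, let $p_v(x)\in F_v$ be the image of
$x\in F_{xN}$ under the composition of these maps along the geodesic from $xN$ to $v$.

We can now define our multipliers. Let $\psi\in A(V)$ and a continuous positive
definite function $\omega$ on $V$ be given, both with compact support and with
$\psi(0)=\omega(0)=1$. For $x,y\in\G$, let $v_0=xN,v_1,\dots,v_d=yN$ be the geodesic
in $T$, and write $d=d(x,y)$. Let $j_i$ be the label of the edge from $v_{i-1}$ to
$v_i$, and put
\[
z_i=p_{v_i}(y)-p_{v_i}(x)\in V\qquad(0\le i\le d).
\]
For $R>0$ set
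\begin{equation}\label{F4.Phi}
\Phi_R(x,y)=\Big(\sum_{i=0}^d\psi(z_i/R)-\sum_{i=1}^d\psi(P_{j_i}z_{i-1}/R)\Big)
\prod_{i=0}^d\omega(z_i/R).
\end{equation}
Then $\Phi_R(x,y)$ depends only on $x^{-1}y$, and $\Phi_R\to1$ pointwise as
$R\to\infty$.

\begin{lemma}\label{L4.2}
For fixed $x$, $R$ and $d$, there are only finitely many $y$ with $d(x,y)=d$ and
$\Phi_R(x,y)\ne0$.
\end{lemma}

\begin{proof}
Since $\omega$ has compact support, $\Phi_R(x,y)\ne0$ implies that $|z_i|\le C$ for all
$i$, with $C$ independent of $y$. For $i<d$ the point $p_{v_i}(y)$ lies on the wall
of the edge from $v_i$ to $v_{i+1}$. That wall therefore meets the ball of radius $C$
about $p_{v_i}(x)$. Only finitely many edges at $v_i$ have this property, because each
map $N/L_j\to V/V_j$ has finite kernel and discrete image. By induction there are
finitely many possibilities for $v_d$. Finally, $y$ is a lattice point of $F_{v_d}$
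within distance $C$ of $p_{v_d}(x)$.
\end{proof}

To estimate Schur norms, fix an end of $T$ and a point $o_v\in F_v$ for each vertex
$v$. Let $x_0=xN,x_1,x_2,\dots$ be the ray from $xN$ to this end, and put
\[
\xi_a(x)=p_{x_a}(x)-o_{x_a},\qquad
\delta_a(x)=p_{x_ax_{a+1}}\big(p_{x_{a+1}}(x)\big)-p_{x_a}(x).
\]
Thus $\delta_a(x)$ is the vector which moves $p_{x_a}(x)$ orthogonally onto the next
wall along the ray. For $a,b\ge0$ let
\[
I_{a,b}=1_{\{x_a=y_b\}},\qquad I'_{a,b}=I_{a,b}-I_{a-1,b-1},\qquad
Z_{a,b}(x,y)=\xi_b(y)-\xi_a(x),
\]
where $I_{a,b}=0$ if an index is negative. Then $\|I'_{a,b}\|_S\le2$. We have
$I'_{a,b}(x,y)=1$ exactly when the two rays first meet at $x_a=y_b$, and in that case
$d(x,y)=a+b$.

Suppose that $I_{a,b}(x,y)=1$, and let $j$ be the label of the edge from $x_a$ to
$x_{a+1}$. Then $Z_{a,b}=p_{x_a}(y)-p_{x_a}(x)$, and the definitions give
\begin{equation}\label{F4.step}
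(1-P_j)Z_{a,b}=\delta_a(x)-\delta_b(y),\qquad Z_{a+1,b+1}=\theta_jP_jZ_{a,b}.
\end{equation}

Suppose next that $I'_{a,b}(x,y)=1$, and let $d=a+b$. The vectors in (\ref{F4.Phi})
are then determined by $z_a=Z_{a,b}$ and the recursions
\begin{equation}\label{F4.rec}
\begin{aligned}
z_{i-1}&=\theta_{-j_i}P_{-j_i}z_i+\delta_{i-1}(x)&&(1\le i\le a),\\
z_i&=\theta_{j_i}P_{j_i}z_{i-1}-\delta_{d-i}(y)&&(a<i\le d).
\end{aligned}
\end{equation}
Indeed, for $i\le a$ the map $p_{v_{i-1}v_i}$ sends $p_{v_i}(y)$ to
$p_{v_{i-1}}(y)$, and sends $p_{v_i}(x)$ to $p_{v_{i-1}}(x)+\delta_{i-1}(x)$. The
case $i>a$ is symmetric.

Write $\Delta_a(x)=(\delta_0(x),\dots,\delta_{a-1}(x))\in V^a$. For fixed $a,b$ and
$\bj=(j_1,\dots,j_d)\in J^d$, the recursions (\ref{F4.rec}) define a linear bijection
from $V^a\times V\times V^b$ onto $V^{d+1}$, taking
$(\Delta_a(x),Z_{a,b},\Delta_b(y))$ to $(z_0,\dots,z_d)$. Let $f_{a,b,\bj}$ be the
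composition of this bijection with the right-hand side of (\ref{F4.Phi}) for $R=1$.
It has compact support, and
\[
\|f_{a,b,\bj}\|_{B(V^{d+1})}\le(2d+1)\|\psi\| .
\]
The labels $j_1,\dots,j_a$ are read from the ray of $x$, and the remaining labels are
read backwards from the ray of $y$. Prescribing them therefore defines a rectangle in
$\G\times\G$, whose indicator function we denote by $U_{a,b,\bj}$. We have shown that
\begin{equation}\label{F4.form}
I'_{a,b}\Phi_R=I'_{a,b}\sum_{\bj\in J^d}U_{a,b,\bj}\,
f_{a,b,\bj}\Big(\frac{\Delta_a(x)}R,\frac{Z_{a,b}}R,\frac{\Delta_b(y)}R\Big).
\end{equation}
The argument of $f_{a,b,\bj}$ is the sum of a function of $x$ and a function of $y$.
Hence Lemma \ref{L4.1} gives
\begin{equation}\label{F4.crude}
\|I'_{a,b}\Phi_R\|_S\le2(2d+1)|J|^d\|\psi\|\qquad\text{for every }R>0 .
\end{equation}

This bound grows exponentially with $d$. We shall do much better on the set of points
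whose displacements avoid the scale $R$. Let $D\in\mathbb N$ and $0<\eta<1$. Call a
vector $\delta$ \emph{short} if $|\delta|\le\eta R$, and \emph{long} if
$|\delta|\ge R/\eta$. Let
\[
X_R=\{x\in\G:\ \text{each of }\delta_0(x),\dots,\delta_D(x)
\text{ is short or long}\}.
\]
Put $\sigma_a(x)=1$ if $\delta_i(x)$ is short for all $i<a$, and $\sigma_a(x)=0$
otherwise. Let $\sigma'_a=\sigma_a-\sigma_{a+1}$, and define
\[
Q_{a,b}=I_{a,b}\,\sigma_a(x)\sigma_b(y)\,\psi(Z_{a,b}/R),\qquad
Q'_{a,b}=I_{a,b}\,\sigma'_a(x)\sigma'_b(y)\,\psi(Z_{a,b}/R).
\]
Both kernels have Schur norm at most $\|\psi\|$. Finally, let
\[
E_{a,b}=Q_{a,b}-I_{a,b}Q_{a+1,b+1}-Q'_{a,b}.
\]

\begin{lemma}\label{L4.3}
Let $\kappa<c<\infty$, $D\in\mathbb N$ and $\e>0$. We can choose $\psi$, $\omega$ and
$\eta$, with $\|\psi\|\le c$, so that for all $R>0$ and all $a,b$ with $a+b\le D$,
\[
\|I'_{a,b}(\Phi_R-Q_{a,b})\|_{X_R}\le\e\quad\text{and}\quad
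\|E_{a,b}\|_{X_R}\le\e .
\]
\end{lemma}

\begin{proof}
Let $\e'=\e/(2(D+2)|J|^{D+1})$. Compactly supported functions are dense in $A(V)$.
We may therefore choose such a function $\psi$ with $\psi(0)=1$, $\|\psi\|\le c$ and
$\df(\psi)\le\e'$. Fix a compactly supported continuous positive definite function
$\omega_0$ with $\omega_0(0)=1$, and let $\omega(z)=\omega_0(sz)$, where $s>0$ is to
be chosen.

Let $f=f_{a,b,\bj}$ with $a+b\le D$. We compute $f(0,z,0)$ by putting $z_a=z$ and all
$\delta$'s equal to zero in (\ref{F4.rec}). For $i\le a$ we then have
$z_{i-1}\in V_{j_i}$, and so
\[
\psi(z_{i-1})-\psi(P_{j_i}z_{i-1})=0 .
\]
For $i>a$ we have
\[
\psi(z_i)-\psi(P_{j_i}z_{i-1})=(\psi\circ\theta_{j_i}-\psi)(P_{j_i}z_{i-1}),
\]
which, as a function of $z$, has norm at most $\e'$ in $B(V)$. It follows that
\[
f(0,z,0)=(\psi(z)+h(z))\,g(sz),
\]
where $\|h\|\le D\e'$, and $g$ is a positive definite function, independent of $s$,
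with $g(0)=1$. There are only finitely many triples $(a,b,\bj)$. By Lemma \ref{L2.1}
we can fix $s$ so that, for all of them,
\begin{equation}\label{F4.f0}
\|f(0,\cdot,0)-\psi\|_{B(V)}\le(D+1)\e' .
\end{equation}

We now choose $\eta$. Since each $f$ has compact support, for small $\eta$ the
corresponding term of (\ref{F4.form}) vanishes whenever an entry of $\Delta_a(x)$ or
$\Delta_b(y)$ is long. On $X_R\times X_R$ we may thus multiply that term by
$\sigma_a(x)\sigma_b(y)$ without changing it. Where this factor is nonzero, all entries
of $\Delta_a(x)/R$ and $\Delta_b(y)/R$ have length at most $\eta$. By Lemma
\ref{L4.1}, if $\eta$ is small enough, replacing them by zero changes the term by at
most $\e'$ in Schur norm, uniformly in $R$. Together with (\ref{F4.f0}) this gives
\[
\|I'_{a,b}(\Phi_R-Q_{a,b})\|_{X_R}\le2|J|^D(D+2)\e'\le\e .
\]

For the second estimate, substitute $\sigma_a=\sigma_{a+1}+\sigma'_a$ and
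$\sigma_b=\sigma_{b+1}+\sigma'_b$ in $Q_{a,b}$. In the two mixed terms, restricted to
$X_R\times X_R$, one of $\delta_a(x)$ and $\delta_b(y)$ is short and the other is long.
By (\ref{F4.step}) we then have $|Z_{a,b}|/R\ge\eta^{-1}-\eta$. Since $\psi$ has
compact support, these terms vanish if $\eta$ is small.

Hence, on the part of $X_R\times X_R$ where the edge from $x_a$ to $x_{a+1}$ has label
$j$, another application of (\ref{F4.step}) gives
\[
E_{a,b}=I_{a,b}\,\sigma_{a+1}(x)\sigma_{b+1}(y)
\Big[\psi\Big(\frac{P_jZ_{a,b}+\delta_a(x)-\delta_b(y)}R\Big)
-\psi\Big(\frac{\theta_jP_jZ_{a,b}}R\Big)\Big].
\]
Both $\delta_a(x)$ and $\delta_b(y)$ are short on the support of this kernel. For small
$\eta$, Lemma \ref{L4.1} allows us to delete them at a cost of at most $\e'$. What
remains has Schur norm at most $\df(\psi)\le\e'$. Summing over $j$, we get
$\|E_{a,b}\|_{X_R}\le2|J|\e'\le\e$.
\end{proof}

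\begin{theorem}\label{T4.4}
We have $\Lambda(\G)\le\kappa$.
\end{theorem}

\begin{proof}
We may assume that $\kappa<\infty$. Fix $c>\kappa$, $0<r<1$, $D\in\mathbb N$ and
$\e>0$, and choose $\psi,\omega,\eta$ by Lemma \ref{L4.3}. Put
$\gamma_D=\sum_{a+b>D}r^{a+b}$ and
\[
K_R=r^{d(x,y)}\,1_{\{d(x,y)\le D\}}\,\Phi_R=\sum_{a+b\le D}r^{a+b}I'_{a,b}\Phi_R .
\]
We claim that for every $R>0$,
\begin{equation}\label{F4.good}
\|K_R\|_{X_R}\le c+5c\gamma_D+\frac{2\e}{(1-r)^2}.
\end{equation}

Let $K=\sum_{a,b\ge0}r^{a+b}I'_{a,b}Q_{a,b}$. This series converges absolutely in
Schur norm, and by Lemma \ref{L4.3},
\[
\|K_R-K\|_{X_R}\le2c\gamma_D+\frac{\e}{(1-r)^2}.
\]
Using $I'_{a,b}Q_{a,b}=Q_{a,b}-I_{a-1,b-1}Q_{a,b}$ and shifting the indices, we obtain
\begin{align*}
K&=\sum_{a,b\ge0}r^{a+b}\big(Q_{a,b}-r^2I_{a,b}Q_{a+1,b+1}\big)\\
&=\sum_{a,b\ge0}r^{a+b}\big((1-r^2)Q_{a,b}+r^2Q'_{a,b}\big)
+r^2\sum_{a,b\ge0}r^{a+b}E_{a,b}.
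\end{align*}
Since $\|E_{a,b}\|_S\le3c$ for all $a,b$, Lemma \ref{L4.3} shows that the last sum has
norm at most $3c\gamma_D+\e(1-r)^{-2}$ on $X_R$.

To estimate the other sum, write $\psi((z'-z)/R)=\langle\alpha(z),\beta(z')\rangle$,
where $\alpha$ and $\beta$ take values in a Hilbert space $H$ and
$\|\alpha(z)\|^2,\|\beta(z')\|^2\le c$. Let $(e_v)$ be the canonical basis of
$\ell_2(\G/N)$, and define a vector in $\ell_2(\G/N)\otimes H\otimes\mathbb C^2$ by
\[
\tilde\alpha(x)=\sum_{a\ge0}r^a\,e_{x_a}\otimes\alpha(\xi_a(x))\otimes
\big(\sqrt{1-r^2}\,\sigma_a(x),\ r\sigma'_a(x)\big).
\]
Define $\tilde\beta(y)$ in the same way from $\beta$. The sum in question equals
$\langle\tilde\alpha(x),\tilde\beta(y)\rangle$. The vertices $x_a$ are distinct and
$\sigma_0=1$, so
\[
\|\tilde\alpha(x)\|^2\le c\sum_{a\ge0}\big(r^{2a}\sigma_a(x)
-r^{2a+2}\sigma_{a+1}(x)\big)=c .
\]
Likewise $\|\tilde\beta(y)\|^2\le c$. This proves (\ref{F4.good}).

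We remove the restriction to $X_R$ by averaging over scales. By (\ref{F4.crude}) there
is a constant $C$, independent of $R$, such that $\|K_R\|_S\le C$. Let
$R_k=R\eta^{-2k}$ for $1\le k\le n$, and write $\chi_k$ for the indicator function of
$X_{R_k}$. The open intervals $(\eta R_k,R_k/\eta)$ are disjoint. Hence, for each
$x\in\G$, we have $\chi_k(x)=0$ for at most $D+1$ values of $k$. Decompose
\[
K_{R_k}=\chi_k(x)\chi_k(y)K_{R_k}+(1-\chi_k(x))K_{R_k}
+\chi_k(x)(1-\chi_k(y))K_{R_k}.
\]
Take the direct sum of factorizations of the $K_{R_k}$, with weights $n^{-1/2}$ on
each side. It shows that the average over $k$ of the second terms has Schur norm at
most $C\sqrt{(D+1)/n}$. The same holds for the third terms. Thus we can fix $n$,
independently of $R$, so that
\[
\Big\|\frac1n\sum_{k=1}^nK_{R_k}\Big\|_S\le c+5c\gamma_D+\frac{3\e}{(1-r)^2}.
\]
By Lemma \ref{L4.2}, this average has the form $\p_R(x^{-1}y)$, where $\p_R$ is
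finitely supported. As $R\to\infty$, it converges pointwise to
$r^{d(x,y)}1_{\{d(x,y)\le D\}}$. Given $r$, we can make the bound as close to $c$ as
we wish by taking $D$ large and $\e$ small. Letting $r\to1$ and $D\to\infty$, we
conclude that $\Lambda(\G)\le c$.
\end{proof}

Theorem \ref{T1} now follows from Proposition \ref{P2.2}, Theorems \ref{T3.3} and
\ref{T4.4}, and (\ref{F1.1}).

\begin{proof}[Proof of Corollary \ref{C1}]
An HNN extension of a sofic group over an abelian subgroup is sofic \cite{CD}. Hence
$\G_q$ is sofic, and thus hyperlinear \cite{ES}. It follows that $VN(\G_q)$ has
Kirchberg's property QWEP \cite{Ki}. Its predual is separable and has the BAP. By
\cite[\S1]{Pi2}, a non-nuclear QWEP von Neumann algebra with such a predual is
isomorphic to $\B(\ell_2)$.

By the main theorem of \cite{Pi2}, the identity of a seemingly injective algebra is a
point-weak$^*$ limit of normal unital positive maps of finite rank. Taking convex
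combinations of their preadjoints shows that the predual has the MAP. This fails for
$A(\G_q)$.
\end{proof}

\section{Algebras with a prescribed approximation constant}

Bounded maps need not tensorize on $C^*$-algebras. The lower bounds for their norms
do, however, and the upper bounds do so when one factor absorbs matrices. Tensor
products of $C^*$-algebras will always carry the minimal norm.

\begin{lemma}\label{L5.1}
Let $X$ and $Y$ be nonzero Banach spaces. Let $Z$ be the completion of $X\otimes Y$ in
a norm such that $\|x\otimes y\|=\|x\|\|y\|$ and $\|f\otimes g\|=\|f\|\|g\|$ for all
$x\in X$, $y\in Y$, $f\in X^*$ and $g\in Y^*$. Then
\[
\bap(Z)\ge\bap(X)\bap(Y).
\]
\end{lemma}

\begin{proof}
For $u=\sum_if_i\otimes x_i\in X^*\otimes X$ and an operator $T$ on $X$, put
$\langle T,u\rangle=\sum_if_i(Tx_i)$ and $\tr u=\langle id_X,u\rangle$. Let $|u|$ be
the supremum of $|\langle T,u\rangle|$ over the finite-rank contractions $T$. A convex
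set of operators has the same closure in the strong and weak operator topologies. By
the Hahn--Banach theorem,
\[
\bap(X)=\sup\{|\tr u|:\ |u|\le1\}.
\]
Given $u$ as above and $v=\sum_jg_j\otimes y_j\in Y^*\otimes Y$, regard $u\otimes v$ as
an element of $Z^*\otimes Z$. Its trace is $\tr u\cdot\tr v$, so it suffices to show
that $|u\otimes v|\le|u||v|$.

Let $T$ be a finite-rank contraction on $Z$, and define a finite-rank operator on $X$
by
\[
T_v(x)=\sum_j(id\otimes g_j)\,T(x\otimes y_j).
\]
If $x\in X$ and $f\in X^*$ have norm one, then $S(y)=(f\otimes id)T(x\otimes y)$ is a
finite-rank contraction on $Y$, and $f(T_vx)=\langle S,v\rangle$. Hence
$\|T_v\|\le|v|$. It follows that
$|\langle T,u\otimes v\rangle|=|\langle T_v,u\rangle|\le|u||v|$.
\end{proof}

\begin{lemma}\label{L5.2}
Let $\G$ be a weakly amenable countable group. Let $\D$ be a unital $C^*$-algebra and
$\M$ a von Neumann algebra, with $\D\cong\D\otimes M_2$ and $\M\cong\M\otimes M_2$.
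Then
\[
\bap(\D\otimes C^*_r(\G))\le\bap(\D)\Lambda(\G),\qquad
\bap\big((\M\bar\otimes VN(\G))_*\big)\le\bap(\M_*)\Lambda(\G).
\]
\end{lemma}

\begin{proof}
Let $c>\bap(\D)$, $c'>\Lambda(\G)$ and $\e>0$. Let $S$ be a finitely supported
multiplier with $\|S\|_{cb}\le c'$, and let $E\subseteq C^*_r(\G)$ be its range. The
algebra $C^*_r(\G)$ is exact (see \cite[Chapter 12]{BO}). Hence $E$ is
$(1+\e)$-completely isomorphic to a subspace of some $M_n$ (see
\cite[Chapter 17]{Pi1}), and we may take $n$ to be a power of $2$.

Since $\D\otimes M_n\cong\D$, there are finite-rank maps $T'_\alpha$ on
$\D\otimes M_n$, of norm at most $c$, which converge pointwise to the identity. Let
$\mathcal U$ be a finite group of unitaries spanning $M_n$. The map
\[
x\mapsto\frac1{|\mathcal U|^2}\sum_{u,v\in\mathcal U}u^*T'_\alpha(uxv)v^*
\]
is an $M_n$-bimodule map, so it has the form $T_\alpha\otimes id_{M_n}$. Here
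$T_\alpha$ has finite rank, $T_\alpha\to id_\D$ pointwise, and
$\|T_\alpha\otimes id_{M_n}\|\le c$. Consequently
\[
\|T_\alpha\otimes S\|\le\|T_\alpha\otimes id_E\|\,\|id_\D\otimes S\|\le(1+\e)cc' .
\]
By choosing first $S$ and then $\alpha$, we can make $T_\alpha\otimes S$ as close as we
wish to the identity on finitely many elementary tensors. This proves the first
inequality.

For the second, take $c>\bap(\M_*)$, and let the $T'_\alpha$ be adjoints of finite-rank
maps converging to the identity of $(\M\otimes M_n)_*$. The same construction gives
normal finite-rank maps $T_\alpha\otimes S$ on $\M\bar\otimes VN(\G)$ with the same
bound. Their preadjoints approximate the identity on the elementary tensors of
$\M_*\otimes A(\G)$, which span a dense subspace of the predual.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\D_0$ be the CAR algebra. It has the MAP, which settles the case $\lambda=1$.
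Suppose that $\lambda>1$, and write $b_q=\bap(C^*_r(\G_q))$. By Theorem \ref{T1},
$b_q>1$.

We construct algebras $\D_n$ with $\D_n\cong\D_n\otimes M_2$ and
$\beta_n=\bap(\D_n)<\lambda$. Given $\D_n$, let $q_n$ be the least positive integer $q$
for which $\beta_n(1+1/q)<\lambda$, and put
\[
\D_{n+1}=\D_n\otimes C^*_r(\G_{q_n}).
\]
By Lemmas \ref{L5.1} and \ref{L5.2} and Theorem \ref{T1},
\[
b_{q_n}\beta_n\le\beta_{n+1}\le(1+1/q_n)\beta_n<\lambda .
\]
If $\sup_n\beta_n<\lambda$, then the $q_n$ take only finitely many values. The numbers
$\beta_n$ would then grow geometrically, which is absurd. Hence
$\sup_n\beta_n=\lambda$.

Let $\A$ be the inductive limit of the $\D_n$. Minimal tensor products and inductive
limits preserve simplicity and exactness, so $\A$ is unital, separable, simple and
exact. Applying the canonical traces to the later tensor factors gives contractive
projections of $\A$ onto $\D_n$, and these converge pointwise to $id_\A$. Therefore
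\[
\bap(\A)=\sup_n\bap(\D_n)=\lambda .
\]

For the factor, start from the hyperfinite ${\rm II}_1$ factor $\M_0$, whose predual
has the MAP. Repeat the construction with $\M_{n+1}=\M_n\bar\otimes VN(\G_{q_n})$,
$\beta_n=\bap((\M_n)_*)$ and $b_q=\bap(A(\G_q))$. Let $\M$ be the infinite tensor
product with respect to the traces. The conditional expectations onto $\M_n$ act as
contractive projections on $\M_*=L_1(\M)$ and converge there pointwise to the identity.
Hence $\bap(\M_*)=\lambda$.
\end{proof}

\section{Remarks and questions}

The constant $\Lambda$ is multiplicative for direct products \cite{CH}. By Lemma
\ref{L5.1}, the direct powers of $\G_q$ are therefore finitely presented weakly
amenable groups for which $\bap(C^*_r(\G))$ and $\bap(A(\G))$ are finite and
arbitrarily large.

Edge groups of rank at least two are needed in our construction. Indeed, suppose that
every $L_j$ is cyclic, and let
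\[
\psi_n(z)=\frac1n\int_0^n\exp(-e^{2s}|z|^2)\,ds .
\]
Each $\theta_j$ multiplies lengths by a constant, so $\df(\psi_n)=O(1/n)$ and
$\kappa=1$. By Theorem \ref{T4.4}, every multiple HNN extension of a finitely
generated free abelian group over cyclic subgroups has $\Lambda=1$.

Our lower bound for $\bap(C^*_r(\G_q))$ comes from a compactness argument, and gives no
numerical value.

\begin{question}
What are $\bap(C^*_r(\G_q))$, $\bap(A(\G_q))$ and $\Lambda(\G_q)$? Are these three
numbers equal?
\end{question}

For the same reason we do not control the product of the constants
$\Lambda(\G_{q_n})$ in the proof of Theorem \ref{T2}.

\begin{question}
Is there, for every $\lambda>1$, a simple $C^*$-algebra whose Banach space
approximation constant and completely bounded approximation constant are both equal to
$\lambda$?
\end{question}

\end{document}
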